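\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\V}{\mathbb{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
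\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Yu}{Yu}
\DeclareMathOperator{\Cusp}{Cusp}

\title[Tame supercuspidal representations of classical groups]{Langlands parameters of tame supercuspidal representations of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For symplectic, special orthogonal and unitary groups over a $p$-adic field with $p\neq2$, we prove that Kaletha's parameter of any non-singular supercuspidal representation equals its parameter in the endoscopic classification. More generally, we express the full parameter of any tame supercuspidal representation in terms of depth-zero parameters. The method is to normalize Yu's construction by Kudla's splitting of a metaplectic group. With this normalization, reducibility points of parabolic induction descend to depth zero with no undetermined twist.
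\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local Langlands correspondence should divide the irreducible smooth representations of a connected reductive group over a $p$-adic field $F$ into finite $L$-packets indexed by $L$-parameters. For classical groups there are two very different constructions. Arthur \cite{Art13} and Mok \cite{Mok15} characterize the packets by twisted endoscopic transfer to $\GL_N$. This covers all representations, but gives no formula for the parameter of a given supercuspidal one. Kaletha \cite{Kal19,Kal21} starts from a discrete parameter which is trivial on $\SL_2(\C)$ and sends wild inertia into a torus, and writes down a packet by means of Yu's construction \cite{Yu01}. We call the members of these packets \emph{non-singular}. They include the toral supercuspidal representations.

Several comparisons are known. For $\GL_N$ and $p\ne2$, Kaletha's correspondence is the usual one by Oi--Tokimoto \cite{OT21}. Oi \cite{Oi26} treats toral representations of quasi-split symplectic and special orthogonal groups for large $p$, by proving the twisted endoscopic character relation for them. Cotner--Feng \cite{CF26a,CF26b} show that the Fargues--Scholze parameter of a tame supercuspidal representation agrees with their extension of Kaletha's on inertia. For non-singular representations they get agreement over an explicit unramified extension of $F$. They get agreement over $F$ if the underlying torus is maximally unramified, or if the group becomes $\SL_n$ over an unramified extension. By \cite{Pen26,DHKZ26}, these results carry over to the semisimplified classical parameters of special orthogonal and unitary groups.

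Another approach computes reducibility points through Hecke algebras. It is due to Blondel--Henniart--Stevens \cite{BHS18} for symplectic groups and to Lust--Stevens \cite{LuS20} in depth zero. In general it determines each constituent of the parameter only up to an unramified twist; see \cite{Tam18,BT21,Tam26} for finer results on particular families.

Our first theorem settles the comparison on the whole domain of Kaletha's construction.

\begin{thm}[Theorem \ref{thm:AK}]\label{thm:A}
Let $p$ be odd and let $H$ be the symplectic, special orthogonal or unitary group of a non-degenerate form over $F$. For every non-singular supercuspidal representation of $H(F)$, Kaletha's parameter is equal to the parameter given by the endoscopic classification. If $H$ is quasi-split, then Kaletha's packets are those of Arthur and Mok.
\end{thm}

As usual, statements about even special orthogonal groups are understood up to the action of the full orthogonal group.

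We deduce Theorem \ref{thm:A} from a result on all representations arising from Yu's construction, which are called \emph{tame}. Let $K$ be the field of scalars of the form defining $H$, so that $[K:F]\le2$. A tame supercuspidal representation of $H$ is built from a twisted Levi subgroup
\[
H^0=H_0\times\U(V_1)\times\dots\times\U(V_n)
\]
and a supercuspidal representation $\pi^0=\pi_0\boxtimes\dots\boxtimes\pi_n$ of $H^0$ which has depth zero up to a twist. Here $V_i$ is a Hermitian space over a tame extension $E_i$ of $K$. The group $H_0$ is of the same kind as $H$, is absent in the unitary case, and we put $E_0=F$. To a choice of $\chi$-data we attach a normalization $\pi^0\mapsto\cY(\pi^0)$ of Yu's construction (Definition \ref{defn:Y}) and explicit tame characters $\mu_i$ of $E_i^\times$ (see \eqref{eq:mu}).

\begin{thm}[Theorem \ref{thm:param}]\label{thm:B}
Let $p$ be odd. For every tame supercuspidal representation $\pi=\cY(\pi^0)$ of $H(F)$, we have
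\[
\phi_\pi\cong\bigoplus_i\Ind_{W_{E_i}}^{W_K}(\phi_{\pi_i}\otimes\mu_i)
\]
as representations of $W_K\times\SL_2(\C)$.
\end{thm}

Here is an outline of the proof, which uses no character formula for $p$-adic groups. By a theorem of M{\oe}glin, $\phi_\pi$ is determined by the reducibility points of representations induced from $\GL_m\times H$ to larger classical groups $G$. We therefore compare parabolic induction on $G$ and on a twisted Levi subgroup $G^0$. Reductions to depth zero of this kind are due to Adler--Fintzen--Mishra--Ohara \cite{AFMO24} and Dat--Fintzen \cite{DF26}. Like the latter authors, we glue finite Heisenberg--Weil representations into a coefficient system on the building of $G^0$. For our purpose we must know exactly which character appears when this construction is commuted with a Jacquet functor, including its unramified part.

To find it, we realize all the finite Heisenberg--Weil representations inside one $p$-adic Weil representation, that of the symplectic space $\Lie G/\Lie G^0$. The group $G^0$ acts on this space through a product of unitary groups, and $\chi$-data are exactly what is needed to define Kudla's splitting \cite{Kud94} over that product. The character we want can then be read off from the mixed model (Theorem \ref{thm:red}, which is not restricted to classical groups). A computation in $\U(1,1)$ shows that the same splitting produces all the auxiliary signs in Kaletha's construction (Proposition \ref{prop:torus}). Related ideas occur in the work of Blondel \cite{Blo12} on Weil representations and $\beta$-extensions, and of Pan \cite{Pan01}, who compared Kudla's splitting with lattice models.

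We close with some remarks on the scope of the results. Theorem \ref{thm:A} gives the twisted endoscopic character relation with $\GL_N$ for all of Kaletha's packets (Corollary \ref{cor:TECR}). We say nothing about twisted endoscopy for other groups, for which \cite{Oi26} also has results. We show that the two labelings of a packet by characters of the component group agree only for regular parameters of symplectic and orthogonal groups and large $p$ (Corollary \ref{cor:label}). As in \cite{Oi26}, the endoscopic classification is taken as given.

\medbreak
\noindent{\bfseries Organization of this paper.}\quad
Section \ref{sec:not} fixes notation, and Section \ref{sec:Kal} recalls the constructions of Yu and Kaletha. Section \ref{sec:Weil} defines $\cY$ and compares it with Kaletha's normalization. Section \ref{sec:red} is about reducibility points. Theorem \ref{thm:B} is proved in Section \ref{sec:class} and Theorem \ref{thm:A} in Section \ref{sec:comp}.

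\section{Notation and assumptions on $p$}\label{sec:not}

\subsection{Fields and groups}
Let $F$ be a finite extension of $\mathbb{Q}_p$. We write $\Gamma_F=\Gamma$, $W_F$, $I_F$, $P_F$, $\fp_F$ and $k_F$ for its absolute Galois group, Weil group, inertia group, wild inertia group, maximal ideal and residue field. We fix a character $\psi$ of $F$ which is trivial on $\fp_F$ but not on the integers. Characters of $E^\times$ are identified with characters of $W_E$, with one normalization of class field theory throughout. We abbreviate $\Ind_{W_E}^{W_K}$ to $\Ind_E^K$. The supercuspidal representation of a general linear group with irreducible parameter $\rho$ is denoted by $\Pi_\rho$.

We use the same letter for an algebraic group and its group of $F$-points. The reduced building of $G$ is $\cB(G)$, the stabilizer of a point $x$ is $G_x$, and the $G_{x,r}$ are the Moy--Prasad subgroups. Normalized parabolic induction and restriction are written $I_P$ and $r_P$.

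\subsection{$\chi$-data}
Put $\Sigma=\Gamma\times\{\pm1\}$. Let $R$ be a finite $\Sigma$-stable set of nonzero characters of a tame torus. For $\alpha\in R$, let $F_\alpha$ and $F_{\pm\alpha}$ be the fields of definition of $\alpha$ and $\{\pm\alpha\}$. If they differ, $\alpha$ is \emph{symmetric}. It is then called ramified or unramified according as $F_\alpha/F_{\pm\alpha}$ is; we write $z\mapsto\bar z$ for the conjugation and $\kappa_\alpha$ for the quadratic character of this extension.

\emph{$\chi$-data} on $R$ are characters $\chi_\alpha$ of $F_\alpha^\times$ such that $\chi_{-\alpha}=\chi_\alpha^{-1}$, $\chi_{\sigma\alpha}=\chi_\alpha\circ\sigma^{-1}$ for $\sigma\in\Gamma$, and $\chi_\alpha|_{F_{\pm\alpha}^\times}=\kappa_\alpha$ for symmetric $\alpha$. We always take them tamely ramified and of finite order. Given a $\Sigma$-equivariant map $R'\to R$, $\beta\mapsto\beta_0$, the \emph{inflated} $\chi$-data on $R'$ are $\chi_\beta=\chi_{\beta_0}\circ\Nr_{F_\beta/F_{\beta_0}}$.

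For a finite extension $E/F$ and a $\Gamma_E$-invariant element $D=\sum m_\alpha[\alpha]$ of $\Z[R]$, define a character of $E^\times$ by
\[
\chi_E^D(z)=\prod_{\alpha\in R/\Gamma_E}\chi_\alpha(\Nr_{EF_\alpha/F_\alpha}z)^{m_\alpha}.
\]
It is multiplicative in $D$, and is inverted if each $[\alpha]$ is replaced by $[-\alpha]$.

\begin{lem}\label{lem:chi}
\begin{enumerate}
\item If $E\subset E'$, then $\chi_{E'}^D=\chi_E^D\circ\Nr_{E'/E}$.
\item For inflated $\chi$-data, $\chi_E^{D}$ does not change if $D\in\Z[R']$ is replaced by its image in $\Z[R]$.
\item Let $(d_\alpha)_{\alpha\in R}$ be a $\Gamma$-equivariant family of characters of an $F$-torus, and $e$ a cocharacter defined over $E$. With $D=\sum_{\alpha\in R}\langle d_\alpha,e\rangle[\alpha]$,
\[
\prod_{\alpha\in R/\Gamma}\chi_\alpha\bigl(d_\alpha(\Nr_{E/F}e(z))\bigr)=\chi_E^D(z).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), decompose each $\Gamma_E$-orbit into $\Gamma_{E'}$-orbits. Part (2) is the transitivity of norms. For (3), we have $d_\alpha(\Nr_{E/F}e(z))=\prod_{\sigma\in\Gamma/\Gamma_E}\sigma(z)^{\langle d_\alpha,\sigma e\rangle}$. The double coset $\Gamma_{F_\alpha}\sigma\Gamma_E$ gives the factor of $\chi_E^D(z)$ indexed by $\sigma^{-1}\alpha$.
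\end{proof}

\subsection{Assumptions on $p$}
We assume that $p$ is odd. In Sections \ref{sec:Kal}--\ref{sec:red}, $G$ is a connected reductive group which splits over a tame extension. We assume that $p$ is good for $G$ and does not divide the orders of the fundamental groups of $G_{\mathrm{der}}$ and $\hat G_{\mathrm{der}}$. For classical and general linear groups, all this holds as soon as $p$ is odd.

\section{The constructions of Yu and Kaletha}\label{sec:Kal}

\subsection{Tame supercuspidal representations}\label{subsec:Yu}
An \emph{admissible pair} $(G^0,\xi)$ consists of a tame twisted Levi subgroup $G^0$ with $Z(G^0)/Z(G)$ anisotropic and a character $\xi$ of $G^0$, trivial on the image of $G^0_{\mathrm{sc}}$, with the following property. If $T\subset G^0$ is a maximal torus split by a tame extension $E$, and $\alpha$ is a root of $T$ outside $G^0$, then $\xi\circ\Nr_{E/F}\circ\alpha^\vee$ is nontrivial on $1+\fp_E$. Multiplying $\xi$ by a depth-zero character will make no difference below.

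The Howe factorization \cite[\S3.6]{Kal19} gives twisted Levi subgroups $G^0\subset\dots\subset G^d=G$, numbers $0<r_0<\dots<r_{d-1}$, and characters $\xi^{(j)}$ of $G^j$, trivial on $G^j_{\mathrm{sc}}$, whose product on $G^0$ is $\xi$. For $j<d$, the character $\xi^{(j)}$ is $G^{j+1}$-generic of depth $r_j$. On each $G^j_{x,r_j}$ it is given by $\exp(y)\mapsto\psi(\langle X_j,y\rangle)$, where $X_j\in(\Lie G^j)^*$ is $G^j$-invariant. For a root $\alpha$ of $G^{j+1}$ outside $G^j$, put $H_\alpha=d\alpha^\vee(1)$. Then
\[
a_\alpha=\langle X_j,H_\alpha\rangle
\]
has valuation $-r_j$.

Let $\V^j$ be the $G^j$-stable complement of $\Lie G^j$ in $\Lie G^{j+1}$. We equip $\V=\bigoplus_{j<d}\V^j$ with the orthogonal sum $B$ of the symplectic forms $\langle X_j,[\,\cdot\,,\cdot\,]\rangle$. It is $G^0$-invariant. The Heisenberg group is $\V\times F$ with the law $(v,t)(v',t')=(v+v',t+t'+B(v,v')/2)$. Let $(h,\cS)$ be its irreducible smooth representation with central character $\psi$, and write $h(v)=h(v,0)$. For $x\in\cB(G^0)$ put
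\[
L_x=\bigoplus_j\V^j_{x,r_j/2},\qquad L_x^+=\bigoplus_j\V^j_{x,(r_j/2)+},\qquad\cS_x=\cS^{h(L_x^+)}.
\]
The lattices $L_x$ and $L_x^+$ are dual to each other under $\psi\circ B$. So $\cS_x$ is the Heisenberg representation of the finite group $(L_x/L_x^+)\times k_F$.

Let $\omega_x$ be the action of $G^0_x$ on $\cS_x$ through the finite Weil representation \cite{Ger77}. If $g$ preserves an isotropic subspace $U$ of $L_x/L_x^+$, then $\omega_x(g)$ acts on the $U$-invariants, and on the $U$-coinvariants, by the Weil representation of $U^\perp/U$ times $\sgn(\det_{\mathbb{F}_p}(g|U))$.

In Yu's notation, put $J^{j+1}_x=(G^j,G^{j+1})_{x,(r_j,r_j/2)}$ and $J_x=G^0_{x,0+}J^1_x\cdots J^d_x$. Yu defines a homomorphism $\iota\colon J_x^{j+1}\to(L_x/L_x^+)\times k_F$ by restriction from a tame splitting field \cite[\S\S10--11]{Yu01}. Over that field it is given on generators by
\begin{equation}\label{eq:iota}
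\iota(\exp v)=(v,0),\qquad\iota(\exp y)=(0,\langle X_j,y\rangle),
\end{equation}
where $v$ is a root vector outside $G^j$ and $y\in(\Lie G^j)_{x,r_j}$. These maps are compatible with conjugation by $G^0$. Yu's irreducible representation $\eta_x$ of $J_x$ on $\cS_x$ is
\begin{equation}\label{eq:eta}
\eta_x(g)=\xi(g)\ \ (g\in G^0_{x,0+}),\qquad
\eta_x(a)=\prod_{i>j}\xi^{(i)}(a)\cdot h(\iota(a))\ \ (a\in J^{j+1}_x).
\end{equation}

Let $\Cusp_\xi(G^0)$ be the set of irreducible supercuspidal representations $\pi^0$ such that $\pi^0\otimes\xi^{-1}$ has depth zero. Each is of the form $\cInd_{G^0_x}^{G^0}\varrho$ with $x$ a vertex, and $(x,\varrho)$ is unique up to conjugacy. Let $ga\in G^0_xJ_x$ act on $\varrho\otimes\cS_x$ by $\varrho(g)\otimes\omega_x(g)\eta_x(a)$. Then
\[
\Yu(\varrho)=\cInd_{G^0_xJ_x}^G(\varrho\otimes\cS_x)
\]
is irreducible and supercuspidal \cite{Yu01,Fin21}. It does not depend on the Howe factorization, and every tame supercuspidal representation has this form (\cite[Proposition 4.24]{HM08}, \cite[\S\S3.5--3.7]{Kal19}).

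\subsection{Kaletha's $L$-packets}\label{subsec:Kal}
Let $S$ be a maximally unramified elliptic maximal torus of $G^0$, with associated vertex $x$. Let $\theta$ be a character of $S$ such that $\theta\xi^{-1}$ has depth zero. We say that $\varrho$, or $\pi^0=\cInd\varrho$, is \emph{of type $(S,\theta)$} if $Z(G^0)$ acts by $\theta$ and $\varrho\xi^{-1}|_{G^0_{x,0}}$ contains a constituent of the Deligne--Lusztig representation attached to $(S,\theta\xi^{-1})$.

No root of $S$ in $G^0$ is ramified symmetric. Kaletha's $\chi$-data $\chi'$ on the set $\Phi(G,S)$ of roots are as follows. For asymmetric $\alpha$, $\chi'_\alpha$ is trivial. For unramified $\alpha$, it is the unramified quadratic character. For ramified $\alpha$, it is determined by
\begin{equation}\label{eq:chiprime}
\chi'_\alpha(2a_\alpha)=\gamma_\alpha,
\end{equation}
where $\gamma_\alpha$ is the Langlands constant of $F_\alpha/F_{\pm\alpha}$ with respect to $\psi\circ\Tr_{F_{\pm\alpha}/F}$.

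For symmetric $\alpha$, choose an $F_\alpha$-rational root vector $X_\alpha$ and define $c_\alpha\in F_{\pm\alpha}^\times$ by $[X_\alpha,\bar X_\alpha]=c_\alpha H_\alpha$. Let $k_\alpha$ be the residue field of $F_\alpha$, and $k_\alpha^1$ its subgroup of norm one if $\alpha$ is unramified. Kaletha's sign character of $S$ is $\epsilon_S=\prod\epsilon_\alpha$, the product over the $\Sigma$-orbits of roots outside $G^0$, where
\[
\epsilon_\alpha(s)=
\begin{cases}
\sgn_{k_\alpha^\times}(\alpha(s))&\text{if $\alpha$ is asymmetric and occurs in $L_x/L_x^+$,}\\
\sgn_{k_\alpha^1}(\alpha(s))&\text{if $\alpha$ is unramified and occurs in $L_x/L_x^+$,}\\
\kappa_\alpha(c_\alpha)&\text{if $\alpha$ is ramified and $\alpha(s)\equiv-1\bmod\fp_{F_\alpha}$,}\\
1&\text{otherwise.}
\end{cases}
\]

For $\chi$-data $\chi$ on $\Phi(G,S)$, let ${}^Lj_\chi\colon{}^LS\to{}^LG$ be the embedding of \cite[\S2.6]{LS87}, and let $\phi_\theta$ be the parameter of $\theta$. Up to conjugacy,
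\begin{equation}\label{eq:zeta}
{}^Lj_\chi\circ\phi_\theta={}^Lj_{\chi'}\circ\phi_{\theta\zeta},\qquad\zeta=\prod_{\alpha\in\Phi(G,S)/\Sigma}\zeta_\alpha.
\end{equation}
Here $\zeta_\alpha(s)=(\chi_\alpha/\chi'_\alpha)(z)$, where $z=\alpha(s)$ for asymmetric $\alpha$, and $z/\bar z=\alpha(s)$ for symmetric $\alpha$.

Let $\phi$ be a discrete parameter which is trivial on $\SL_2(\C)$ and sends $P_F$ into a torus. We use the following description of Kaletha's packet of $\phi$.
\begin{quote}
(K) Each member is $\Yu(\varrho)$ for some $\varrho$ of type $(S,\vartheta\epsilon_S)$, where $G^0,\xi,S,\vartheta$ are as above and $\phi={}^Lj_{\chi'}\circ\phi_\vartheta$.
\end{quote}
For regular parameters this is the construction of \cite[\S5]{Kal19}, reviewed in \cite[\S3]{Oi26}. The general construction \cite{Kal21} uses the twisted Yu construction of \cite{FKS23} and other $\chi$-data $\chi''$. The twisting character restricts on $S$ to $\epsilon_S\epsilon_\flat$, where the quadratic character $\epsilon_\flat$ is the $\zeta$ of \eqref{eq:zeta} for $\chi''$ \cite[\S\S3, 4.2]{FKS23}. So (K) holds in general.

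\section{Weil representations attached to $\chi$-data}\label{sec:Weil}

\subsection{Kudla's splitting}
Let $A$ be a quadratic \'etale algebra over a finite extension $A_\pm$ of $F$. Let $\chi$ be a character of $A^\times$ extending the character of $A_\pm^\times$ attached to $A$. A non-degenerate skew-Hermitian $A$-module $W$ is a symplectic $F$-space by means of $\Tr_{A/F}$. Let $\cS_W$ be its Heisenberg representation. For an isotropic submodule $U$, the space of $U$-coinvariants of $\cS_W$ is $\cS_{U^\perp/U}$.

\begin{lem}\label{lem:Kudla}
There are smooth representations $\omega_{W,\chi}$ of $\U(W)$ on $\cS_W$, with $\omega_{W,\chi}(g)h(v)=h(gv)\omega_{W,\chi}(g)$, having the following properties.
\begin{enumerate}
\item The restriction of $\omega_{W_1\oplus W_2,\chi}$ to $\U(W_1)\times\U(W_2)$ is $\omega_{W_1,\chi}\boxtimes\omega_{W_2,\chi}$.
\item If $g$ preserves an isotropic submodule $U$, it acts on the $U$-coinvariants by
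\[
\chi({\det}_A(g|U))\,|{\det}_F(g|U)|_F^{1/2}\,\omega_{U^\perp/U,\chi}(g).
\]
\item Suppose that $W$ is obtained by restriction of scalars from a skew-Hermitian module $W'$ over $A'=A\otimes_{A_\pm}A'_\pm$. Then $\omega_{W,\chi}|_{\U(W')}=\omega_{W',\chi\circ\Nr_{A'/A}}$.
\end{enumerate}
\end{lem}

\begin{proof}
This is well known (cf.\ \cite[\S1]{HKS96}); we recall the argument. Two actions compatible with $h$ differ by a character. A character of $\U(W)$ which is trivial on the stabilizer of a Lagrangian submodule is trivial.

If $A$ is split, then $\U(W)$ is a general linear group, and its action in the Schr\"odinger model satisfies (1) and (2), determinants being taken componentwise. Let $A$ be a field. For hyperbolic $W$, \cite[Theorem 3.1]{Kud94} gives an action satisfying (2) for Lagrangian $U$. By the remark above it is unique, and (1) holds for hyperbolic spaces. In general, let $W^-$ be $W$ with the opposite form, and define $\omega_{W,\chi}$ by restricting $\omega_{W\oplus W^-,\chi}$ to $\U(W)\times1$. Then (1) follows. Property (2) follows from (1) on a Levi factor of the stabilizer of $U$. The unipotent radical acts on the coinvariants by a character fixed by the Levi factor, hence trivially.

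For (3), replace $W'$ by $W'\oplus W'^-$. By (2), both sides then agree on the stabilizer of the diagonal.
\end{proof}

\subsection{A normalization of Yu's construction}\label{subsec:Y}
Let $(G^0,\xi)$ be admissible. Fix a tame torus $Z$ with a homomorphism to $G^0$ whose image has centralizer $G^0$ in $G$. Fix $\chi$-data on a set $R\subset X^*(Z)$ containing the weights of $Z$ on $\V$.

We have an orthogonal decomposition $\V=\bigoplus_{\alpha\in R/\Sigma}W_\alpha$. For symmetric $\alpha$, the summand $W_\alpha$ is identified with the weight space $\V_\alpha(F_\alpha)$, and $B$ is the trace of the skew-Hermitian form $B(u,\bar v)$ over $A=F_\alpha$. For asymmetric $\alpha$, we have $W_\alpha=\V_\alpha(F_\alpha)\oplus\V_{-\alpha}(F_\alpha)$, which is skew-Hermitian over $A=F_\alpha\times F_\alpha$. Using the characters $\chi_\alpha$ and $(\chi_\alpha,\chi_{-\alpha})$ respectively, and the map $G^0\to\prod\U(W_\alpha)$, we get a representation
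\[
\omega\colon G^0\to\GL(\cS).
\]
By Lemma \ref{lem:Kudla}, it does not change if we replace $Z$ by $Z(G^0)^\circ$ and inflate the $\chi$-data. We have $\omega(g)\cS_x=\cS_{gx}$, and $\omega(g)$ transports $\eta_x$ to $\eta_{gx}$. By Schur's lemma there is a character $\epsilon_x$ of $G^0_x$ with $\omega|_{\cS_x}=\epsilon_x\omega_x$.

\begin{lem}\label{lem:prop}
The group $G^0_{x,0+}$ acts trivially on $\cS_x$ through $\omega$. The character $\epsilon_x$ is trivial on all pro-$p$ subgroups of $G^0_{x,0}$.
\end{lem}

\begin{proof}
Let $W=W_\alpha$, with the self-dual filtration $W_t=W\cap\bigoplus_j\V^j_{x,r_j/2+t}$. Since $p$ is odd, the induced filtration of $W\oplus W^-$ is the sum of its intersections with the diagonal $\Delta$ and the antidiagonal $\nabla$. Consider the group of isometries of $W\oplus W^-$ which preserve the filtration and act trivially on its graded pieces. It contains the image of $G^0_{x,0+}\times1$, and it acts by a character on the vectors fixed by $W_{0+}\oplus W_{0+}$. By the Iwahori decomposition, it is generated by elements preserving $\Delta$ or $\nabla$. The fixed vectors have nonzero image in the coinvariants of either Lagrangian. As $\chi_\alpha$ is tame, Lemma \ref{lem:Kudla}(2) shows that the character is trivial.

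A maximal pro-$p$ subgroup of $G^0_{x,0}$ is $G^0_{y,0+}$ for some $y$, which we may take so close to $x$ that $L_x^+\subset L_y^+\subset L_y\subset L_x$. It acts trivially on $\cS_y\subset\cS_x$ through $\omega$, by the first part. It also does so through $\omega_x$, by the formula recalled in Section \ref{subsec:Yu} with $U=L_y^+/L_x^+$.
\end{proof}

\begin{defn}\label{defn:Y}
For $\pi^0=\cInd\varrho\in\Cusp_\xi(G^0)$, put $\cY(\pi^0)=\cY_G(\pi^0)=\Yu(\varrho\otimes\epsilon_x)$. In other words, $\cY$ is Yu's construction with $\omega$ in place of $\omega_x$.
\end{defn}

Every tame supercuspidal representation is of this form. Moreover, $\cY$ does not depend on the Howe factorization. Indeed, the weight spaces of $Z(G^0)^\circ$ on $\V$ are absolutely irreducible under $G^0$, and $\xi$ determines each $a_\beta$ up to a principal unit. So a change of factorization multiplies the form on each $W_\alpha$ by a principal unit of $F_{\pm\alpha}$. This is the square of a principal unit, and so $\epsilon_x$ is unchanged.

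\subsection{Comparison with Kaletha's normalization}
Let $S\subset G^0$ and $x$ be as in Section \ref{subsec:Kal}. We define $\chi$-data on $\Phi(G,S)$, again denoted by $\chi$: outside $G^0$ we inflate from $R$, and on $\Phi(G^0,S)$ we take $\chi'$. Let $\zeta$ be as in \eqref{eq:zeta}.

\begin{prop}\label{prop:torus}
We have $\epsilon_x|_S=\epsilon_S\cdot\zeta$.
\end{prop}

\begin{proof}
Decompose $\V$ and $L_x$ according to the $\Sigma$-orbits of roots $\alpha$ of $S$. By Lemma \ref{lem:Kudla}(1) and (3), $\epsilon_x|_S$ is a product over these orbits. The factor for $\alpha$ is the ratio $\varepsilon$ of $\omega_{W,\chi_\alpha}$ to the finite Weil representation, where $W$ has rank one. Let $L\supset L^+$ be the lattices in $W$. We show that $\varepsilon=\epsilon_\alpha\zeta_\alpha$.

\emph{Asymmetric $\alpha$.} Here $\alpha(s)$ is a unit. On the coinvariants of the root space of $\alpha$, the element $s$ acts by $\chi_\alpha(\alpha(s))$ in the $p$-adic representation. In the finite one it acts by $\sgn_{k_\alpha^\times}(\alpha(s))$ if $L\ne L^+$, and trivially otherwise. This is the claim.

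\emph{Unramified $\alpha$.} Put $n=1$ if $L\ne L^+$ and $n=0$ otherwise. The ratio $\varepsilon$ extends to the stabilizer of $L\oplus L$ in $\U(W\oplus W^-)$. This is a hyperspecial subgroup, generated by its elements preserving $\Delta$ or $\nabla$. If such an element $g$ acts on that line by $z$, then $\det g=z/\bar z$ and
\[
\varepsilon(g)=\chi_\alpha(z)\sgn_{k_\alpha^\times}(z)^n.
\]
For units $z$, the right-hand side is a character of $z/\bar z$. So the formula holds on the whole stabilizer, with $z$ any unit such that $\det g=z/\bar z$. As $\sgn_{k_\alpha^\times}(z)=\sgn_{k_\alpha^1}(z/\bar z)$ and $\chi'_\alpha(z)=1$, the claim follows.

\emph{Ramified $\alpha$.} The space $L/L^+$ is symplectic of dimension at most one over $k_\alpha$, so $L=L^+$. Both $\varepsilon$ and $\epsilon_\alpha\zeta_\alpha$ are trivial on principal units, so it suffices to compute $\varepsilon(-1)$. In the basis $X_\alpha$, the form on $W=F_\alpha$ is $bu\bar v$, where $b=c_\alpha a_\alpha=-\bar b$. In $W\oplus W^-$ put
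\[
e=(1,1),\qquad f=-(2b)^{-1}(1,-1).
\]
These vectors are isotropic and $\langle e,f\rangle=1$. Define $m(z)$, $w$ and $n(t)$, for $t\in F_{\pm\alpha}$, by sending $(e,f)$ to $(ze,\bar z^{-1}f)$, $(f,-e)$ and $(e,f+te)$ respectively. The isometry $(-1,1)$ sends $e$ to $2bf$ and $f$ to $(2b)^{-1}e$. Hence it equals $w\,m(2b)$.

We use the Schr\"odinger model on functions on $F_\alpha f$. There $n(t)$ multiplies the value at $yf$ by $\psi(\Tr_{F_{\pm\alpha}/F}(ty\bar y))$. So $\SL_2(F_{\pm\alpha})$ acts by the Weil representation of the norm form, and $w$ acts by $\gamma_\alpha^{-1}$ times a Fourier transform \cite[Lemma 1.2, Proposition 1.3]{JL70}. The vector fixed by $L\oplus L$ is the characteristic function of a lattice. Applying $w\,m(2b)$ and evaluating at $0$, we see that $\varepsilon(-1)$ is a positive multiple of $\chi_\alpha(2b)\gamma_\alpha^{-1}$. Both numbers have absolute value one. By \eqref{eq:chiprime},
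\[
\varepsilon(-1)=\kappa_\alpha(c_\alpha)\cdot(\chi_\alpha/\chi'_\alpha)(2a_\alpha).
\]
This is the claim, since $z=2a_\alpha$ satisfies $z/\bar z=-1$.
\end{proof}

\begin{cor}\label{cor:K}
Each member of Kaletha's packet of $\phi$ is $\cY(\pi^0)$ for some $\pi^0$ of type $(S,\theta)$, where $\phi={}^Lj_\chi\circ\phi_\theta$. This holds for any choice of $Z$ and of $\chi$-data on $R$.
\end{cor}

\begin{proof}
With the notation of (K), take $\pi^0=\cInd(\varrho\epsilon_x^{-1})$ and $\theta=\vartheta\zeta^{-1}$. By Lemma \ref{lem:prop}, $\epsilon_x$ is trivial on the unipotent elements of the reductive quotient, so twisting by it commutes with Deligne--Lusztig induction. Now apply Proposition \ref{prop:torus} and \eqref{eq:zeta}.
\end{proof}

\section{Descent of reducibility points}\label{sec:red}

We keep the data of Section \ref{subsec:Y}.

\subsection{A coefficient system}
Let $\tau$ be an admissible representation of $G$. For $x\in\cB(G^0)$, put
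\[
\tau_x=\Hom_{J_x}(\cS_x,\tau).
\]
An element $g\in G^0$ maps $\tau_x$ to $\tau_{gx}$ by $f\mapsto\tau(g)\circ f\circ\omega(g)^{-1}$. By \eqref{eq:eta} and Lemma \ref{lem:prop}, $G^0_{x,0+}$ acts on $\tau_x$ by $\xi$.

\begin{lem}\label{lem:local}
Each $x$ is the center of an open ball $U_x$ with the following property. For $y\in U_x$ we have $\cS_y\subset\cS_x$, and restriction to $\cS_y$ is an isomorphism from the $\xi$-eigenspace of $G^0_{y,0+}$ in $\tau_x$ onto $\tau_y$.
\end{lem}

\begin{proof}
For $y$ close to $x$ we have $G^0_{x,0+}\subset G^0_{y,0+}\subset G^0_{y,0}\subset G^0_{x,0}$, $J^j_y\subset J^j_x$, and $L_x^+\subset L_y^+\subset L_y\subset L_x$. Extend $\eta_x$ to $J'=G^0_{y,0+}J_x$ by letting $G^0_{y,0+}$ act by $\xi\omega$. The subgroup $J_y$ of $J'$ preserves $\cS_y$ and acts on it by $\eta_y$. On $G^0_{y,0+}$ this is Lemma \ref{lem:prop}. On $J_y^j$ it holds because the formulas \eqref{eq:iota} and \eqref{eq:eta}, written for a torus whose apartment contains $x$ and $y$, do not involve the point.

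The groups $J'$ and $J_y$ differ only along the root groups outside $G^0$. Hence
\[
[J':J_y]=[L_x:L_y]=\dim\cS_x/\dim\cS_y.
\]
Since $\cS_x$ is irreducible, it is induced from $\cS_y$ as a representation of $J'$. The lemma follows by Frobenius reciprocity.
\end{proof}

For a representation $\tau^0$ of $G^0$, let $(\tau^0)^x$ be the $\xi$-eigenspace of $G^0_{x,0+}$. We use the same notation for Levi subgroups of $G^0$.

\begin{prop}\label{prop:tau0}
There is a representation $\tau^0$ of $G^0$ of finite length, together with a $G^0$-equivariant family of identifications $\tau_x=(\tau^0)^x$, such that the injections $i_{x,y}\colon\tau_y\to\tau_x$ given by Lemma \ref{lem:local} become inclusions.
\end{prop}

\begin{proof}
We have $i_{x,z}=i_{x,y}i_{y,z}$ for $y\in U_x$ and $z\in U_x\cap U_y$, since both sides are inverse to restriction. If $x$ and $y$ lie in the same facet, $i_{x,y}$ is bijective. So the $\tau_x$ form a local system on each facet $c$, which is constant because $c$ is convex. Let $\tau_c$ be its space of sections. For a face $c'$ of $c$, define $\tau_c\to\tau_{c'}$ by $i_{x,y}$ with $x\in c'$ and $y\in c\cap U_x$. This is independent of $y$, since $c\cap U_x$ is convex. It is locally constant in $x$, hence independent of $x$, and it is transitive.

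After twisting by $\xi^{-1}$, we have an equivariant coefficient system in which $G^0_{c,0+}$ acts trivially on $\tau_c$, and each transition map identifies $\tau_c$ with the $G^0_{c,0+}$-invariants of $\tau_{c'}$. By the main theorem of \cite{Lan21}, any such system is the system of invariants of a depth-zero representation. That representation has finite length, because the $\tau_x$ are finite-dimensional and there are finitely many orbits of vertices.
\end{proof}

\subsection{Jacquet modules}
Let $P^0=M^0N^0$ be a maximal proper parabolic subgroup of $G^0$, and let $A_M$ be the maximal split central torus of $M^0$. The centralizer $M$ of $A_M$ in $G$ is a maximal Levi subgroup. Let $P=MN$ be the parabolic subgroup with $P\cap G^0=P^0$. We have
\[
\V=\fn\oplus\V_M\oplus\bar\fn,\qquad\fn=\V\cap\Lie N,\quad\V_M=\V\cap\Lie M,
\]
where $\fn$ and $\bar\fn$ are isotropic and in duality. The pair $(M^0,\xi)$ is admissible in $M$. We obtain a Howe factorization for it by restriction, merging equal consecutive terms. Its symplectic space is $\V_M$. We use the same $Z$ and $\chi$-data for $M$, and mark the resulting objects with $M$.

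For $\alpha\in R$, let $d_\alpha$ be the determinant of $M^0$ on the weight space $\fn_\alpha$. Define
\begin{equation}\label{eq:delta}
\delta(m)=\prod_{\alpha\in R/\Gamma}\chi_\alpha(d_\alpha(m))\qquad(m\in M^0).
\end{equation}
This is a unitary character of depth zero. It does not change if $\fn$ is replaced by $\bar\fn$, since $\bar\fn_\alpha$ is dual to $\fn_{-\alpha}$. Let $\ev\colon\cS\to\cS^M$ be the projection to the $\fn$-coinvariants. Lemma \ref{lem:Kudla}(2) gives
\begin{equation}\label{eq:ev}
\ev\circ\,\omega(mn)=\delta(m)\,|\det(m|\fn)|^{1/2}\,\omega^M(m)\circ\ev\qquad(m\in M^0,\ n\in N^0).
\end{equation}

Fix a vertex $x$ of $\cB(M^0)$. Given a representation of $M^0_{x,0}$ on which $M^0_{x,0+}$ acts by $\xi$, a subscript ``cusp'' denotes the part which becomes cuspidal after twisting by $\xi^{-1}$.

\begin{prop}\label{prop:Jacquet}
As representations of $M^0_x$,
\[
(r_{P^0}\tau^0)^x_{\mathrm{cusp}}\cong\delta^{-1}\otimes\Hom_{J^M_x}(\cS^M_x,r_P\tau)_{\mathrm{cusp}}.
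\]
\end{prop}

\begin{proof}
The points of $\cB(G^0)$ lying over $x$ form a line $\ell$, stable under $M^0_x$. Let $y\in\ell$. The lattices $L_y$ and $L_y^+$ split along $\fn\oplus\V_M\oplus\bar\fn$. In the mixed model, $\cS_y$ is therefore the space of $\cS_x^M$-valued functions on $(\bar\fn\cap L_y)/(\bar\fn\cap L_y^+)$, and $\ev$ is evaluation at $0$. By \eqref{eq:iota} and \eqref{eq:eta}, $\ev$ identifies the $(N\cap J_y)$-coinvariants of $\cS_y$ with $\cS^M_x$, as representations of $J^M_x$.

Let $q\colon\tau\to\tau_N$ and $q^0\colon\tau^0\to\tau^0_{N^0}$ be the projections to the unnormalized Jacquet modules. By the preceding paragraph, we can define
\[
u_y\colon\tau_y\to\Hom_{J^M_x}(\cS^M_x,\tau_N)\quad\text{by}\quad q\circ f=u_y(f)\circ\ev.
\]
Clearly $u_z\circ i_{z,y}=u_y$ for $y\in U_z\cap\ell$. By \eqref{eq:ev}, $u_y$ is invariant under $N^0\cap G^0_{y,0}$, and
\begin{equation}\label{eq:equiv}
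u_{my}(mf)=\delta(m)^{-1}|\det(m|\fn)|^{-1/2}\,m\cdot u_y(f)\qquad(m\in M^0_x).
\end{equation}

From now on we restrict to cuspidal parts. Outside a discrete subset of $\ell$, the point $y$ is generic in the sense of Kim--Yu. For such $y$, the groups $G^0_{y,0}$ and $M^0_{x,0}$ have the same reductive quotient. For each irreducible $\varrho_0$ with $\varrho_0\xi^{-1}$ cuspidal, the pair $(G^0_{y,0}J_y,\varrho_0\otimes\cS_y)$ is a $G$-cover of $(M^0_{x,0}J^M_x,\varrho_0\otimes\cS^M_x)$ \cite[Theorem 7.5]{KY17}. For a cover, the Jacquet projection is bijective on isotypic components \cite[Theorem 7.9]{BK98}. Hence $u_y$ is bijective. The same results for $G^0$ show that $q^0\colon\tau_y\to(\tau^0_{N^0})^x$ is bijective. So there is a unique isomorphism $v_y$ with $u_y=v_y\circ q^0$ on $\tau_y$.

We claim that $v_y$ does not depend on the generic point $y$. Let $z\in\ell$, and let $y$ and $y'$ be generic points close to $z$ on either side. Label them so that $G^0_{y,0+}=(N^0\cap G^0_{z,0})G^0_{z,0+}$. Then $\tau_y$ is the space of $(N^0\cap G^0_{z,0})$-invariants in $\tau_z$. The maps $u_z$ and $v_y\circ q^0$ are both invariant under this group, and they agree on $\tau_y$. By averaging, they agree on $\tau_z$. Restricting to $\tau_{y'}$ gives $v_{y'}=v_y$, which proves the claim.

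Now \eqref{eq:equiv} describes the behavior of this single isomorphism under all of $M^0_x$. Since $|\det(m|\fn)|$ is the quotient of the modulus characters of $P$ and $P^0$, the proposition follows.
\end{proof}

\subsection{Reducibility points}
Assume that some $w\in G^0\smallsetminus M^0$ normalizes $M^0$. Then $w$ also normalizes $M$. Let $\nu\neq1$ be a positive unramified character of $M$ with $w\nu=\nu^{-1}$. We use the following theorem of Harish-Chandra and Silberger (\cite[\S5.4]{Sil79}, \cite{Sil80}), for $G$ and for $G^0$.
\begin{quote}
(S) Let $\sigma$ be an irreducible unitary supercuspidal representation of $M$. Then $I_P(\sigma\nu^s)$ is reducible for some real $s$ if and only if $w\sigma\cong\sigma$. In that case $s$ is unique up to sign.
\end{quote}

\begin{thm}\label{thm:red}
Let $\sigma^0\in\Cusp_\xi(M^0)$ be unitary and let $s$ be real. If $I_{P^0}(\sigma^0\nu^s)$ is reducible, then so is $I_P(\cY_M(\sigma^0\delta)\nu^s)$.
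\end{thm}

\begin{proof}
Put $\sigma=\cY_M(\sigma^0\delta)$. By (S), $w\sigma^0\cong\sigma^0$. Conjugation by $w$ preserves $\delta$ and all the data defining $\cY_M$, so $w\sigma\cong\sigma$. Hence $I_P(\sigma\nu^t)$ is reducible for some real $t$. By (S), it suffices to show that $I_{P^0}(\sigma^0\nu^t)$ is reducible, for then $t=\pm s$.

The representation $I_P(\sigma\nu^t)$ has an irreducible subquotient $\tau$ with $r_P\tau\cong\sigma\nu^t$. Write $\sigma^0=\cInd_{M^0_x}^{M^0}\varrho$ and put $Q=(r_{P^0}\tau^0)^x_{\mathrm{cusp}}$. By Proposition \ref{prop:Jacquet}, $A_M$ acts on $Q$ by the central character of $\sigma^0\nu^t$. In particular $Q$ is semisimple. By the same proposition and Frobenius reciprocity,
\[
\Hom_{M^0_x}(\varrho\nu^t,Q)\cong\Hom_M(\cY_M(\sigma^0\delta\nu^t),\sigma\nu^t)=\C.
\]
So $\sigma^0\nu^t$ occurs exactly once in $r_{P^0}\tau^0$, and $\sigma^0\nu^{-t}$ does not occur if $t\ne0$.

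Choose an irreducible subquotient of $\tau^0$ whose Jacquet module contains $\sigma^0\nu^t$. It is a subquotient of $I_{P^0}(\sigma^0\nu^t)$. It is a proper one, because the Jacquet module of $I_{P^0}(\sigma^0\nu^t)$ has the two constituents $\sigma^0\nu^{t}$ and $\sigma^0\nu^{-t}$.
\end{proof}

\section{Tame supercuspidal representations of classical groups}\label{sec:class}

\subsection{Classical groups and their parameters}
Let $[K:F]\le2$, and let $V$ be a $K$-space with a non-degenerate form. The form is symplectic or quadratic if $K=F$, and Hermitian or skew-Hermitian otherwise. Let $H=H(V)$ be the identity component of the isometry group. We exclude the split torus $\SO_2$, for which there is nothing to prove. Let $\std\colon\hat H\rtimes W_K\to\GL_N(\C)$ be the standard representation. It determines a parameter up to equivalence, and up to the outer automorphism in the even orthogonal case.

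For a representation $\rho$ of $W_K$, let $\rho^*$ be its conjugate dual with respect to $K/F$; we call $\rho$ self-dual if $\rho^*\cong\rho$. A parameter is discrete if and only if its composition with $\std$ contains no sum $\rho\oplus\rho^*$. It is then a sum of distinct irreducible self-dual representations, all having a sign that depends only on $H$.

Let $\pi$ be an irreducible supercuspidal representation of $H$. We write $\phi_\pi$ for the composition with $\std$ of its parameter in the endoscopic classification. For irreducible self-dual $\rho$, let $s(\rho,\pi)$ be the number $s\ge0$ such that $\Pi_\rho|\det|_K^s\boxtimes\pi$ induces reducibly, or $0$ if there is none. Let $S_a$ be the irreducible representation of $\SL_2(\C)$ of dimension $a$.

\begin{thm}[M{\oe}glin]\label{thm:Moe}
We have $\phi_\pi=\bigoplus\rho\boxtimes S_a$, where $\rho$ runs over the irreducible self-dual representations of $W_K$, and $a$ over the positive integers with $2s(\rho,\pi)-1-a\in2\Z_{\ge0}$.
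\end{thm}

See \cite{Moe14,Xu17} for quasi-split groups and \cite{MR18} for the others. If $\pi$ has depth zero, then $\phi_\pi$ is trivial on $P_F$ \cite{LuS20}. In the unitary case, twisting $\pi$ by $\xi\circ\det$ twists $\phi_\pi$ by $\tilde\xi(z)=\xi(z/\bar z)$.

We next compute $\std\circ{}^Lj_\chi$. For $\GL_N$ this is due to Tam \cite{Tam16}. Let $S$ be a tame maximal torus of $H$. The nonzero weights of $\std$ are cocharacters $e$ of $S$. Let $F_e\supset K$ be the field of definition of $e$, and put
\[
\theta_e(z)=\theta(\Nr_{F_e/F}e(z)),\qquad D_e=\sum_{\beta\in\Phi(H,S),\ \langle\beta,e\rangle>0}\langle\beta,e\rangle[\beta].
\]

\begin{lem}\label{lem:std}
The nonzero weight spaces of $\std\circ{}^Lj_\chi\circ\phi_\theta$ form the representation
\[
\bigoplus_{e\bmod\Gamma_K}\Ind_{F_e}^K\bigl(\theta_e\cdot\chi_{F_e}^{D_e}\bigr).
\]
The zero weight occurs only for symplectic $H$, where it carries the determinant of this sum. The same formula holds for general linear groups.
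\end{lem}

\begin{proof}
We must find the character by which $W_E$, for $E=F_e$, acts on the line of weight $e$. The parameter $\phi_\theta$ contributes $\theta_e$. The restriction of ${}^Lj_\chi$ to $W_E$ is the embedding over $E$ attached to the $\chi$-data $\chi_\beta\circ\Nr_{EF_\beta/F_\beta}$. One sees this by choosing the coset representatives in \cite[\S2.5]{LS87} compatibly with the double cosets modulo $W_E$; see also \cite{Sch24}.

Choose a Borel subgroup for which $e$ is the highest weight. The image of $w\in W_E$ is $r(w)n(w)\rtimes w$, where $n(w)$ is the Tits lift of a Weyl element fixing $e$. Both $n(w)$ and the pinned action of $w$ fix the highest weight vector. The cochain $r$ is a product over the $(\Gamma_E\times\{\pm1\})$-orbits of roots, and the orbits orthogonal to $e$ act trivially on that vector. Any other orbit is asymmetric over $E$, and its positive half $\{\langle\beta,e\rangle>0\}$ is $\Gamma_E$-stable. Its factor in $r$ is therefore the parameter of the character $\chi_\beta\circ\Nr_{EF_\beta/F_\beta}\circ\beta$ of $S(E)$. Composing with $e$ and taking the product gives $\chi_E^{D_e}$.
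\end{proof}

\subsection{Admissible pairs}\label{subsec:pairs}
Let $(H^0,\xi)$ be an admissible pair in $H$. Decomposing $V$ under the anisotropic torus $Z(H^0)^\circ$ gives
\[
V=V_0\oplus V_1\oplus\dots\oplus V_n,\qquad H^0=H(V_0)\times\U(V_1)\times\dots\times\U(V_n).
\]
Here $V_0$ is the fixed space, which we omit in the unitary case. For $i\ge1$, $V_i$ is a Hermitian or skew-Hermitian space for a quadratic extension $E_i/E_{i,\pm}$, with $E_i/K$ tame. Put $E_0=F$. Up to a depth-zero character, $\xi=\prod_{i\ge1}\xi_i\circ\det$.

Let $Z$ be the product of the norm-one tori of the $E_i/E_{i,\pm}$. For $i\geq1$, let $\Lambda_i\cong\Hom_K(E_i,\bar F)$ be the set of its weights on $V_i\otimes_K\bar F$. Put $\Lambda_0=\{0\}$ if $K=F$, even when $V_0=0$, and let $\Lambda=\bigsqcup\Lambda_i$. We write $V_\lambda$ for the weight spaces. Each $\lambda\in\Lambda_i$ identifies $E_i$ with $F_\lambda$. Let $\xi_\lambda$ be the restriction to $P_F$ of the resulting character $\tilde\xi_i$ of $W_{F_\lambda}$, with $\xi_\lambda=1$ for $\lambda=0$.

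We may assume that
\begin{equation}\label{eq:distinct}
\text{the characters $\xi_\lambda$, for $\lambda\in\Lambda$, are pairwise distinct.}
\end{equation}
Indeed, admissibility says that $\xi_\lambda\ne\xi_{\lambda'}$ whenever $\lambda-\lambda'$ is the nonzero restriction of a root. This covers all pairs except possibly $(\lambda,-\lambda)$ and $(\lambda,0)$ with $K=F$. Since $p$ is odd, \eqref{eq:distinct} can fail only if $\xi_\lambda=1$ for some $\lambda\in\Lambda_i$ with $i\geq1$. Then $H$ is even orthogonal, $V_0=0$, $\dim_FV_i=2$, and $i$ is unique. In that case $\U(V_i)=\SO(V_i)$, and we rename $V_i$ as $V_0$.

Fix $\chi$-data on $R=\{\lambda-\lambda'\mid\lambda\ne\lambda'\in\Lambda\}$; this defines $\cY$. For $\lambda\ne\lambda'$ put
\[
n(\lambda,\lambda')=
\begin{cases}
\dim V_{\lambda'}+1&\text{if $\lambda'=-\lambda$ and $H$ is symplectic,}\\
\dim V_{\lambda'}-1&\text{if $\lambda'=-\lambda$ and $H$ is orthogonal,}\\
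\dim V_{\lambda'}&\text{otherwise.}
\end{cases}
\]
For each $i$, choose $\lambda\in\Lambda_i$, identify $E_i$ with $F_\lambda$, and define
\begin{equation}\label{eq:mu}
\mu_i=\chi_{E_i}^{D_\lambda},\qquad D_\lambda=\sum_{\lambda'\in\Lambda\smallsetminus\{\lambda\}}n(\lambda,\lambda')[\lambda-\lambda'].
\end{equation}
By the equivariance of $\chi$-data, $\mu_i$ does not depend on $\lambda$, and $\mu_i(\bar z)=\mu_i(z)^{-1}$ for $i\geq1$. Likewise $\mu_0^2=1$.

\subsection{Computation of the parameter}

\begin{thm}\label{thm:param}
For $\pi^0=\boxtimes_i\pi_i\in\Cusp_\xi(H^0)$ and $\pi=\cY(\pi^0)$, we have
\[
\phi_\pi\cong\bigoplus_i\Ind_{E_i}^K(\phi_{\pi_i}\otimes\mu_i).
\]
\end{thm}

\begin{proof}
Fix $i$ and $\lambda\in\Lambda_i$, and write $E=E_i$. Let $\rho$ be an irreducible representation of $W_E$ occurring in $\phi_{\pi_i}$, and let $k=\dim\rho$. Then $P_F$ acts on $\rho$ by $\xi_\lambda$. By \eqref{eq:distinct} and Clifford theory, the representations $\Ind_{E}^K(\rho\mu_i)$ are irreducible, and pairwise distinct as $(i,\rho)$ varies. The two sides of the theorem have the same dimension. By Theorem \ref{thm:Moe}, it therefore suffices to prove that $\Ind_{E}^K(\rho\mu_i)$ is self-dual and
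\begin{equation}\label{eq:s}
s(\Ind_E^K(\rho\mu_i),\pi)=s(\rho,\pi_i).
\end{equation}

Let $Y=E^k$. Replace $V_i$ by its sum with the hyperbolic space $Y\oplus Y^*$, and let $G^0\subset G$ be the groups obtained in this way from $H^0\subset H$. Extend $\xi$ to $G^0$ by the same formula. By \eqref{eq:distinct}, the pair $(G^0,\xi)$ is admissible. We keep the same $Z$ and $\chi$-data. Let $P$ be the stabilizer of $Y$, so that
\[
M=\GL_K(Y)\times H,\qquad M^0=\GL_E(Y)\times H^0.
\]
Take $\nu=|\det_K|_K$ on $\GL_K(Y)$. It restricts to $|\det_E|_E$ on $\GL_E(Y)$. Put
\[
C=\sum_{\lambda'\in\Lambda_i\smallsetminus\{\lambda\}}[\lambda-\lambda'],\qquad\mu'=\chi_E^C.
\]

\emph{Step 1: the general linear factor.} We claim that, for $\Pi_{\rho'}\in\Cusp_\xi(\GL_E(Y))$,
\begin{equation}\label{eq:GL}
\cY_{\GL_K(Y)}(\Pi_{\rho'})\ \text{ has parameter }\ \Ind_E^K(\rho'\mu'^k).
\end{equation}
Let $E'/E$ be unramified of degree $k$ and $S=E'^\times$. Then $\Pi_{\rho'}$ is the unique representation of type $(S,\theta)$ for some $\theta$. By Corollary \ref{cor:K} and its proof, $\cY(\Pi_{\rho'})$ is the regular supercuspidal representation with Kaletha parameter ${}^Lj_\chi\circ\phi_\theta$. Here it does not matter whether $\GL_K(Y)$ is viewed over $F$ with $\psi$, or over $K$ with $\psi\circ\Tr_{K/F}$, because $\chi'$, $\epsilon_S$ and $\zeta$ are defined orbit by orbit.

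By \cite[Theorem 1.1]{OT21}, for odd $p$ Kaletha's parameter of a regular supercuspidal representation of a general linear group is its usual parameter. We apply this, and Lemma \ref{lem:std}, to both $\GL_K(Y)$ and $\GL_E(Y)$. If $e$ lies over $\lambda$, the roots outside $\GL_E(Y)$ contribute $kC$ to the image of $D_e$ in $\Z[R]$. Now \eqref{eq:GL} follows from Lemma \ref{lem:chi}(1) and (2).

\emph{Step 2: the character $\delta$.} Each $d_\alpha$ is a product of powers of the determinants on the weight spaces of $Y$ and $V$, and of their conjugates. So $\delta$ is trivial on $H(V_0)$ and has the form $\delta_Y\circ\det$ on $\GL_E(Y)$ and $\delta_j\circ\det$ on $\U(V_j)$. We claim that
\begin{equation}\label{eq:deltas}
\delta_Y=\mu_i\mu'^k,\qquad\tilde\delta_i=\mu'^{2k}\ \ (\text{if }i\ne0).
\end{equation}
We use Lemma \ref{lem:chi}(3). For $\delta_Y$ we take a cocharacter $e$ over $E$ scaling a line in $Y_\lambda$, so that $\Nr_{E/F}e(z)$ has determinant $z$ on $Y$. For $\tilde\delta_i$ we take a cocharacter $e'$ scaling a line in $V_\lambda$, so that $\Nr_{E/F}e'(z)$ has determinant $z/\bar z$ on $V_i$.

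Suppose that $K=F$. Then $\Lie N$ is the sum of $\Hom(V,Y)$ and of $\operatorname{Sym}^2Y$ in the symplectic case, or $\wedge^2Y$ in the orthogonal case. For $e$, the first summand contributes $\sum_{\lambda'\ne\lambda}\dim V_{\lambda'}[\lambda-\lambda']$. If $i\ne0$, the second contributes $k[\lambda-\lambda']$ for each $\lambda'\in\Lambda_i\smallsetminus\{\pm\lambda\}$, together with $(k+1)[2\lambda]$ or $(k-1)[2\lambda]$ respectively. If $i=0$, it contributes nothing. The total is $D_\lambda+kC$. For $e'$, the spaces $\Hom(V_{-\lambda},Y_{-\lambda'})$ and $\Hom(V_\lambda,Y_{\lambda'})$, with $\lambda'\in\Lambda_i\smallsetminus\{\lambda\}$, contribute $k[\lambda-\lambda']$ and $-k[\lambda'-\lambda]$. This gives \eqref{eq:deltas}.

Suppose that $K\ne F$. Over $\bar F$, $\Lie N$ is the sum of $\Hom_K(V,Y)$, $\Hom_K(Y^*,V)$ and $\Hom_K(Y^*,Y)$, with scalars extended from $K$. For $e$, the first and third summands contribute $D_\lambda$ and $kC$. For $e'$, the first and second contribute $-k[\lambda'-\lambda]$ and $k[\lambda-\lambda']$ for each $\lambda'\in\Lambda_i\smallsetminus\{\lambda\}$. Again we get \eqref{eq:deltas}.

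\emph{Step 3: conclusion.} Let $\delta'$ be the character $\prod_{j\ge1}\delta_j\circ\det$ of $G^0$. By \eqref{eq:deltas}, its restriction to $\GL_E(Y)$ is $\mu'^{2k}\circ\det$; for $i=0$ both are trivial. Put $\sigma^0=(\Pi_\rho\boxtimes\pi^0)\otimes\delta'^{-1}$. As $\delta'$ is a character of $G^0$, the representation $I_{P^0}(\sigma^0\nu^s)$ is reducible at $s=s(\rho,\pi_i)$. By \eqref{eq:deltas},
\[
\sigma^0\delta=\Pi_{\rho\mu_i\mu'^{-k}}\boxtimes\pi^0.
\]
By \eqref{eq:GL}, $\cY_M(\sigma^0\delta)=\Pi_{\Ind_E^K(\rho\mu_i)}\boxtimes\pi$. Theorem \ref{thm:red} and (S) now give the self-duality and \eqref{eq:s}.
\end{proof}

\section{Comparison of the two correspondences}\label{sec:comp}

\subsection{The depth-zero case}
Let $S$ be a maximally unramified elliptic maximal torus of $H$, and $\theta$ a character of $S$. Put $\phi_{(S,\theta)}=\std\circ{}^Lj_{\chi'}\circ\phi_\theta$, where all the $\chi'_\alpha$ are unramified.

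\begin{prop}\label{prop:zero}
Let $\pi$ be a depth-zero supercuspidal representation of $H$ of type $(S,\theta)$. If $\phi_{(S,\theta)}$ is discrete, then $\phi_\pi\cong\phi_{(S,\theta)}$.
\end{prop}

\begin{proof}
Write $\phi=\phi_{(S,\theta)}$. We first compare the restrictions to $I_K$. If $H$ is even orthogonal with ramified discriminant, inertia exchanges one pair $\pm e$ of weights of $\std$. If $H$ is an odd ramified unitary group, exactly one weight $e$ is sent to $-e$ by an element of $I_F$. Call these weights exceptional. All other weights are fixed by $I_K$.

The reductive quotient of $H_{x,0}$ is a product of two finite classical groups. The characters $\theta_e|_{I_K}$, for non-exceptional $e$, correspond to the eigenvalues of the semisimple element dual to $\theta$, with one eigenvalue $1$ omitted for each symplectic factor. Let $\rho$ and $\rho'$ be the two self-dual members of a class of irreducible tame representations modulo unramified twists. Lust and Stevens \cite[\S8]{LuS20} compute $\lfloor s(\rho,\pi)^2\rfloor+\lfloor s(\rho',\pi)^2\rfloor$ from these eigenvalues. By Theorem \ref{thm:Moe}, this number is the multiplicity of $\rho|_{I_K}$ in $\phi_\pi|_{I_K}$. Their result amounts to
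\[
\phi_\pi|_{I_K}\cong\Bigl(\bigoplus_{e\text{ non-exceptional}}\theta_e|_{I_K}\Bigr)\oplus
\begin{cases}
1&\text{symplectic, or odd ramified unitary,}\\
1\oplus\sgn&\text{even orthogonal, ramified,}\\
0&\text{otherwise,}
\end{cases}
\]
where $\sgn$ is the quadratic character of $I_K$. For exceptional $e$, the character $\theta_e$ is unramified. So Lemma \ref{lem:std} gives $\phi_\pi|_{I_K}\cong\phi|_{I_K}$.

Consider a class $\{\rho,\rho'\}$ which occurs in $\phi$. If $\dim\rho>1$, or if $K/F$ is unramified quadratic, then $\rho$ and $\rho'$ have opposite signs. The class then occurs once in $\phi$, hence once in $\phi_\pi$, and the sign forces the same member to occur in both.

Otherwise $\rho$ and $\rho'$ are characters, both of the sign prescribed by $H$. The class occurs at most twice, and it occurs in $\phi_\pi$ only with $S_a$ for odd $a$. So $a=1$. If it occurs twice, both parameters contain $\rho\oplus\rho'$.

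There remain the classes of such characters which occur exactly once. There are at most two of them if $K=F$, and at most one if $K/F$ is ramified. The other classes contribute even dimensions, so their number is congruent to $N$ modulo $2$. There are none for odd orthogonal groups, since characters have the wrong sign. For symplectic groups there is one, and it is determined by $\det\phi_\pi=\det\phi=1$.

The remaining cases are one class for an odd ramified unitary group, and two classes for an even orthogonal group. In the latter case $\det\phi_\pi=\det\phi$ is ramified, and the two parameters differ in both classes or in neither. In both cases $H$ is quasi-split, and the characters in question come from the exceptional weights. These weights belong to a factor of $S$ which is a ramified $\U(1)$. Hence $\phi_\pi$ is $\phi_{(S,\theta)}$ or $\phi_{(S,\theta')}$, where $\theta'/\theta$ is the nontrivial depth-zero character of this factor. We have $\theta'(-1)=-\theta(-1)$.

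The embedding ${}^Lj_{\chi'}$ is built from coroots of $\hat H$ and Tits lifts. So the central character attached by Langlands to $\phi_{(S,\theta)}$ is $\theta|_{Z(H)}$, and similarly for $\theta'$. The central character of $\pi$ is the one attached to $\phi_\pi$. For unitary groups this follows from the character relation defining the packet \cite{Mok15}; for even orthogonal groups see \cite[\S6]{Xu16}. As $Z(H)$ acts on $\pi$ by $\theta$, we get $\phi_\pi\cong\phi$.
\end{proof}

\subsection{The general case}

\begin{thm}\label{thm:AK}
Let $p$ be odd. Let $\phi$ be a discrete parameter of $H$ which is trivial on $\SL_2(\C)$ and sends $P_F$ into a torus. Then $\phi_\pi\cong\std\circ\phi$ for every member $\pi$ of Kaletha's packet of $\phi$. If $H$ is quasi-split, this packet is the packet of Arthur or Mok.
\end{thm}

\begin{proof}
By Corollary \ref{cor:K}, $\pi=\cY(\pi^0)$ with $\pi^0$ of type $(S,\theta)$ and $\phi={}^Lj_\chi\circ\phi_\theta$. In the notation of Section \ref{subsec:pairs}, write $S=\prod S_i$ and $\theta=\prod\theta_i$. Then $\pi_i$ is of type $(S_i,\theta_i)$. Put $\phi_i=\phi_{(S_i,\theta_i)}$, where $\U(V_i)$ is viewed over $E_{i,\pm}$.

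Let $e$ be a weight of $\std$ scaling a line in $V_\lambda$. The roots with $\langle\beta,e\rangle>0$ are the differences of the weight of that line and another weight of $S$ on $V\otimes_K\bar F$. They have pairing $1$ with $e$, apart from the opposite weight. That weight gives a root with pairing $2$ in the symplectic case, and no root in the orthogonal case. Hence the part of $D_e$ outside $H^0$ maps to $D_\lambda$. Lemmas \ref{lem:chi} and \ref{lem:std} give
\begin{equation}\label{eq:Kal}
\std\circ\phi\cong\bigoplus_i\Ind_{E_i}^K(\phi_i\otimes\mu_i),
\end{equation}
except that in the symplectic case we have not yet matched the characters on the zero weight spaces of $\std\circ\phi$ and $\phi_0\otimes\mu_0$.

Suppose that $i\ne0$, or that $H$ is not symplectic. Then $\phi_i$ is discrete. Indeed, $\mu_i$ is self-dual, so a summand $\rho\oplus\rho^*$ of $\phi_i$ would give such a summand of $\std\circ\phi$. Proposition \ref{prop:zero}, applied after twisting by $\xi^{-1}$, gives $\phi_{\pi_i}\cong\phi_i$.

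Let $H$ be symplectic. Both $\phi_\pi$ and $\phi_{\pi_0}$ have trivial determinant, $\dim\phi_{\pi_0}$ is odd, and $\mu_0^2=1$. By Theorem \ref{thm:param}, the terms $i\neq0$ in \eqref{eq:Kal} therefore have total determinant $\mu_0$. So both sides of \eqref{eq:Kal} have trivial determinant, and the remaining characters match. The preceding paragraph now applies to $i=0$ as well. In all cases, \eqref{eq:Kal} and Theorem \ref{thm:param} give $\phi_\pi\cong\std\circ\phi$.

For quasi-split $H$, both packets are in bijection with the set of characters of the centralizer of $\phi$ modulo $Z(\hat H)^\Gamma$ \cite{Kal21,Art13,Mok15}. So the inclusion is an equality. In the even orthogonal case Arthur's packet consists of orbits under the orthogonal group, and we must check that Kaletha's packet meets each orbit at most once. Suppose it contains $\pi$ and its outer conjugate $\pi'$. By transport of structure, $\phi$ is equivalent to its outer conjugate. So $\phi_\pi$ has a constituent $\rho$ of odd dimension, and $s(\rho,\pi)=1$. The nontrivial Weyl element for $\GL_{\dim\rho}\times H$ acts on $H$ by an outer automorphism. Hence (S) gives $\pi'\cong\pi$.
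\end{proof}

\subsection{Two consequences}
Let $H$ be quasi-split, viewed as a twisted endoscopic group of $\GL_N(K)$, and let $\phi$ be as in Theorem \ref{thm:AK}. Let $\Pi$ be the representation of $\GL_N(K)$ induced from the supercuspidal representations that Kaletha attaches to the constituents of $\std\circ\phi$. Let $\tilde\Pi$ be its Whittaker-normalized extension to the twisted space.

\begin{cor}\label{cor:TECR}
For every test function $f$ on the twisted space, with transfer $f^H$, we have
\[
\operatorname{tr}\tilde\Pi(f)=\sum_\pi\operatorname{tr}\pi(f^H),
\]
where $\pi$ runs over Kaletha's packet of $\phi$.
\end{cor}

\begin{proof}
By \cite{OT21}, $\Pi$ has parameter $\std\circ\phi$. By Theorem \ref{thm:AK}, the identity is then the one that defines the packets in \cite[Theorem 2.2.1]{Art13} and \cite[Theorem 3.2.1]{Mok15}.
\end{proof}

\begin{cor}\label{cor:label}
Let $H$ be quasi-split symplectic or special orthogonal, and let $\phi$ be regular. Suppose that $p$ is large enough for the endoscopic character identities of \cite[\S4.4]{FKS23} to hold. Then, for a fixed Whittaker datum, Kaletha and Arthur attach the same character of the component group to each member of the packet of $\phi$.
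\end{cor}

\begin{proof}
An element $s$ of the centralizer of $\phi$ satisfies $s^2=1$. It defines an endoscopic group $H'$, which is a product of quasi-split classical groups, and a parameter $\phi'$ of $H'$ to which Theorem \ref{thm:AK} applies. So the two constructions give the same stable character for $\phi'$; for even orthogonal groups we use only test functions invariant under the outer automorphism. By \cite[\S4.4]{FKS23} and \cite[Theorem 2.2.1]{Art13}, the Whittaker-normalized transfer of this stable character is $\sum_\pi\langle s,\pi\rangle\operatorname{tr}\pi$ for either labeling. The corollary follows from the linear independence of characters.
\end{proof}

\begin{thebibliography}{AFMO24}
\bibitem[AFMO24]{AFMO24} J. Adler, J. Fintzen, M. Mishra and K. Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.
\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.
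\bibitem[Blo12]{Blo12} C. Blondel, \emph{Repr\'esentation de Weil et $\beta$-extensions}, Ann. Inst. Fourier 62 (2012).
\bibitem[BHS18]{BHS18} C. Blondel, G. Henniart and S. Stevens, \emph{Jordan blocks of cuspidal representations of symplectic groups}, Algebra Number Theory 12 (2018).
\bibitem[BT21]{BT21} C. Blondel and G. K.-F. Tam, \emph{Base change for ramified unitary groups: the strongly ramified case}, J. Reine Angew. Math. 774 (2021).
\bibitem[BK98]{BK98} C. Bushnell and P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).
\bibitem[CF26a]{CF26a} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I: Kaletha's parametrization}, arXiv:2609.16381.
\bibitem[CF26b]{CF26b} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.
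\bibitem[DHKZ26]{DHKZ26} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[DF26]{DF26} J.-F. Dat and J. Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\Z}[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.
\bibitem[Fin21]{Fin21} J. Fintzen, \emph{On the construction of tame supercuspidal representations}, Compos. Math. 157 (2021).
\bibitem[FKS23]{FKS23} J. Fintzen, T. Kaletha and L. Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).
\bibitem[G\'er77]{Ger77} P. G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra 46 (1977).
\bibitem[HM08]{HM08} J. Hakim and F. Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008).
\bibitem[HKS96]{HKS96} M. Harris, S. Kudla and W. Sweet, \emph{Theta dichotomy for unitary groups}, J. Amer. Math. Soc. 9 (1996).
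\bibitem[JL70]{JL70} H. Jacquet and R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, 1970.
\bibitem[Kal19]{Kal19} T. Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. 32 (2019).
\bibitem[Kal21]{Kal21} T. Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.
\bibitem[KY17]{KY17} J.-L. Kim and J.-K. Yu, \emph{Construction of tame types}, Progr. Math. 323, 2017.
\bibitem[Kud94]{Kud94} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).
\bibitem[Lan21]{Lan21} T. Lanard, \emph{Equivalence of categories between coefficient systems and systems of idempotents}, Represent. Theory 25 (2021).
\bibitem[LS87]{LS87} R. Langlands and D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[LuS20]{LuS20} J. Lust and S. Stevens, \emph{On depth zero $L$-packets for classical groups}, Proc. London Math. Soc. 121 (2020).
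\bibitem[M{\oe}14]{Moe14} C. M{\oe}glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614, 2014.
\bibitem[MR18]{MR18} C. M{\oe}glin and D. Renard, \emph{Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-d\'eploy\'es}, Lecture Notes in Math. 2221, 2018.
\bibitem[Mok15]{Mok15} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Oi26]{Oi26} M. Oi, \emph{Twisted endoscopic character relation for toral supercuspidal $L$-packets of classical groups}, arXiv:2603.15113.
\bibitem[OT21]{OT21} M. Oi and K. Tokimoto, \emph{Local Langlands correspondence for regular supercuspidal representations of $\GL(n)$}, Int. Math. Res. Not. (2021).
\bibitem[Pan01]{Pan01} S.-Y. Pan, \emph{Splittings of the metaplectic covers of some reductive dual pairs}, Pacific J. Math. 199 (2001).
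\bibitem[Pen26]{Pen26} H. Peng, \emph{Fargues--Scholze correspondence and endoscopic classification for special orthogonal and unitary groups}, preprint, 2026.
\bibitem[Sch24]{Sch24} D. Schwein, \emph{Formal degree of regular supercuspidals}, J. Eur. Math. Soc. 26 (2024).
\bibitem[Sil79]{Sil79} A. Silberger, \emph{Introduction to harmonic analysis on reductive $p$-adic groups}, Math. Notes 23, Princeton, 1979.
\bibitem[Sil80]{Sil80} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).
\bibitem[Tam16]{Tam16} G. K.-F. Tam, \emph{Admissible embeddings of $L$-tori and the essentially tame local Langlands correspondence}, Int. Math. Res. Not. (2016).
\bibitem[Tam18]{Tam18} G. K.-F. Tam, \emph{Endoscopic classification of very cuspidal representations of quasi-split unitary groups}, arXiv:1510.03963.
\bibitem[Tam26]{Tam26} G. K.-F. Tam, \emph{Endoscopic liftings and parameters of epipelagic representations for classical groups}, arXiv:2609.28189.
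\bibitem[Xu16]{Xu16} B. Xu, \emph{On a lifting problem of $L$-packets}, Compos. Math. 152 (2016).
\bibitem[Xu17]{Xu17} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\mathrm{Sp}(N)$ and $\SO(N)$}, Manuscripta Math. 154 (2017).
\bibitem[Yu01]{Yu01} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\end{thebibliography}

\end{document}
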